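\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\Gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ol}{\overline}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cdim}{Cdim}
\DeclareMathOperator{\capa}{cap}

\title[Resistance forms on continua]{Resistance forms on continua of conformal dimension less than two}
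\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a doubling continuum carries a local resistance form whose resistance metric is quasisymmetric to the given metric if and only if it is of bounded turning and has conformal dimension less than two. No symmetry or self-similarity is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,d)$ be a \emph{continuum}, that is, a compact connected metric space with more than one point. Let $\F$ be a uniformly dense subspace of $C(X)$ containing the constants. A non-negative quadratic form $\E$ on $\F$ is called a \emph{local resistance form} if it has the following properties.
\begin{itemize}
\item[(R.1)] $\E$ vanishes exactly on the constants, and makes $\F/\R$ a Hilbert space.
\item[(R.2)] The quantity
$$R(x,y):=\sup\{|u(x)-u(y)|^2: u\in\F,\ \E(u)\le1\}$$
is finite and induces the topology of $X$.
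\item[(R.3)] If $u\in\F$, then $\bar u:=\min\{\max\{u,0\},1\}\in\F$ and $\E(\bar u)\le\E(u)$.
\item[(R.4)] $\E(u,v)=0$ whenever $u,v\in\F$ have disjoint supports.
\end{itemize}
The notion is due to Kigami. The function $R$ is a metric, called the \emph{resistance metric}. For every finite Borel measure $\mu$ of full support, $(\E,\F)$ is a strongly local regular Dirichlet form on $L^2(\mu)$, so it defines a Laplacian and a diffusion on $X$; see \cite{Ki1,Ki2}. The form reflects the geometry of $X$ when $R$ is quasisymmetric to $d$. If in addition $\mu$ is doubling, the heat kernel obeys sub-Gaussian estimates after a quasisymmetric change of metric \cite[Chapter 15]{Ki2}. A basic problem of analysis on fractals is to decide which spaces carry such a form.

The known constructions use special features of the space. For finitely ramified fractals there is an extensive theory \cite{BP,Ki1,Sab}. It has been applied to some finitely ramified Julia sets \cite{RT,CHQSS}. On a tree it is enough to find a geodesic metric, and Bonk--Meyer \cite{BM2} found one for every doubling tree of bounded turning.

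The infinitely ramified case began with the work of Barlow--Bass \cite{BB} and Kusuoka--Zhou \cite{KZ} on Sierpi\'nski carpets, later extended by Cao--Qiu \cite{CQ1}. These proofs use the symmetries of the square to compare conductances in different directions. Kigami \cite{Ki4} turned this comparison into a hypothesis, \emph{conductive homogeneity}, under which a form can be constructed. The hypothesis is hard to check without symmetry, and there is a carpet-like set with no standard self-similar energy \cite{CQ2}.

In the opposite direction, Kigami \cite{Ki3} and Sasaya \cite{Sas} bounded the conformal dimension by a spectral dimension. In particular a doubling continuum with a form as above has conformal dimension less than two. To our knowledge the converse has been open, even for general grid carpets and for carpet Julia sets. We prove it here. The conformal dimension $\Cdim$, the Assouad dimension $\dim_A$ and the other metric notions are recalled in \S\ref{sec:pre}.

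\begin{theorem}\label{thm:main}
Let $(X,d)$ be a doubling continuum. Then $X$ carries a local resistance form with $R$ quasisymmetric to $d$ if and only if $X$ is of bounded turning and $\Cdim X<2$. In this case
\begin{equation}\label{eq:formula}
\inf\,\dim_A(X,R)=\frac{\Cdim X}{2-\Cdim X},
\end{equation}
where the infimum is over all such forms.
\end{theorem}

The new parts are the existence of the form and the inequality ``$\le$'' in \eqref{eq:formula}. The latter shows that the bound of Kigami and Sasaya is sharp on every such space; see Remark \ref{rmk:spectral}.

\begin{corollary}\label{cor:examples}
Each of the following spaces carries a local resistance form whose resistance metric is quasisymmetric to its usual metric:
\begin{itemize}
\item[(1)] every continuum obtained by dividing a square into $\ell\times\ell$ equal squares, keeping an arbitrary proper subset of them, and iterating;
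\item[(2)] the Julia set of every postcritically finite rational map with non-empty Fatou set;
\item[(3)] the boundary of every one-ended hyperbolic group of conformal dimension less than two.
\end{itemize}
\end{corollary}

Our forms are not unique. We do not claim that they are self-similar in (1), or invariant under the dynamics in (2) and (3).

The plan of the proof comes from the construction of invariant graphs by Cui--Gao--Zeng \cite{CGZ}, which extends work of Bonk--Meyer \cite{BM1} and Cannon--Floyd--Parry \cite{CFP}. They draw a finite graph by cutting arcs where they meet earlier pieces. They then approximate each edge, inside a thin pipe, by an arc of a much finer graph, repeat this at all scales, and pass to a limit. We do the same with electrical networks. At each scale we draw a graph in $X$, and give a large conductance to the part of the finer network that lies in a thin pipe around it. Because the dimension is less than two, the rest of the finer network conducts very little. So the graph decides how current flows, and no symmetry is needed.

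Two points require new arguments. First, there is no map with which to pull back one graph to all scales. We therefore construct a graph at each scale with uniform separation constants. Second, the errors in \cite{CGZ} are displacements, and their sum converges. Our errors are constant factors in energy estimates, and their product would diverge. We remove them by placing isolated bottlenecks on the graph and adjusting each one to have conductance exactly one. This resets the constants at each step. It also forces the induction to run from fine scales to coarse ones.

The use of multiplicative weights over all scales to change a metric quasisymmetrically is familiar from \cite{Ca,Ki3}. The separation device in Lemma \ref{lem:cover} is due to Mackay \cite{Ma}.

In \S\ref{sec:pre} we collect the background. In \S\ref{sec:admissible} we define admissible networks, state Theorems \ref{thm:scale}, \ref{thm:limit} and \ref{thm:necessary}, and deduce Theorem \ref{thm:main} and Corollary \ref{cor:examples} from them. The graphs, which we call wirings, are built in \S\ref{sec:wiring}. The three theorems are proved in \S\ref{sec:scale}, \S\ref{sec:limit} and \S\ref{sec:necessary}.

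\medskip
\noindent\textbf{Notation.}

$\bullet$ $B(x,r)$ and $\ol B(x,r)$ are the open and closed balls, and $\N(A,r):=\{x:\dist(x,A)<r\}$.

$\bullet$ A \emph{subcontinuum} is a non-empty compact connected subset, possibly a point.

$\bullet$ A set is \emph{$r$-separated} if its distinct points are at distance at least $r$. An \emph{$r$-net} is a maximal $r$-separated set. The open $r$-balls around the points of an $r$-net cover $X$.

\section{Preliminaries}\label{sec:pre}

\subsection{Metric spaces}
The \emph{Assouad dimension} $\dim_A(X,d)$ is the infimum of the numbers $Q$ for which the following holds with some constant $C_0\ge1$.
\begin{itemize}
\item[(G.1)] For $0<r\le s$, every $r$-separated subset of a ball of radius $s$ has at most $C_0(s/r)^Q$ points.
\end{itemize}
The space is \emph{doubling} if $\dim_A(X,d)<\infty$. It is of \emph{bounded turning} if there is $L$ such that any two points $x,y$ lie in a subcontinuum of diameter at most $L\,d(x,y)$.

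A metric $d'$ is \emph{quasisymmetric} to $d$ if there is a homeomorphism $\eta$ of $[0,\infty)$ with
$$\frac{d'(x,y)}{d'(x,z)}\le\eta\Big(\frac{d(x,y)}{d(x,z)}\Big)\qquad(x\neq z).$$
This is an equivalence relation, and it preserves both doubling and bounded turning \cite{TV}. The \emph{conformal dimension} $\Cdim X$ is the infimum of $\dim_A(X,d')$ over all such $d'$. For continua it equals the Ahlfors regular conformal dimension \cite[Theorem 14.16]{He}.

\begin{lemma}\label{lem:normal}
Let $X$ be a continuum of bounded turning and let $Q>\Cdim X$. After a quasisymmetric change of metric, $\diam X=1/2$, condition \textup{(G.1)} holds, and
\begin{itemize}
\item[\textup{(G.2)}] any two points $x,y$ lie in a subcontinuum of diameter $d(x,y)$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a quasisymmetric metric $d_1$ with $\dim_A(X,d_1)<Q$. Let $d_2(x,y)$ be the least $d_1$-diameter of a subcontinuum containing $x$ and $y$. The minimum exists, since the subcontinua form a compact set in the Hausdorff metric. By bounded turning, $d_2$ is a metric bi-Lipschitz to $d_1$. Every subcontinuum has the same diameter in $d_1$ and $d_2$. So a multiple of $d_2$ has the stated properties.
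\end{proof}

The next statement is a consequence of the theorem of Carrasco Piaggio \cite[Theorem 1.3]{Ca}, also found by Keith--Kleiner, that the conformal dimension is the critical exponent of combinatorial modulus. It is used only in \S\ref{sec:necessary}.

\begin{lemma}\label{lem:modulus}
Let $X$ be a doubling continuum and $p>0$. Suppose that for every $\lambda\ge1$ there is a function $\tau$, with $\tau(\theta)\to0$ as $\theta\to0$, such that the following holds. For all $x\in X$, $r>0$, small $\theta>0$ and every $\theta r$-separated set $Z$, there is $\rho:Z\to[0,\infty)$ with $\sum_Z\rho^p\le\tau(\theta)$ and
$$\rho(z_0)+\dots+\rho(z_m)\ge1$$
for every sequence in $Z$ with $z_0\in B(x,4r)$, $z_m\notin B(x,5r)$ and $d(z_i,z_{i+1})\le\lambda\theta r$. Then $\Cdim X\le p$.
\end{lemma}

\subsection{Networks}
A \emph{network} on a finite set $\Omega\subset X$ is a function $c:\Omega\times\Omega\to[0,\infty)$, not necessarily symmetric. We call $y$ a \emph{neighbor} of $x$ if $c(x,y)>0$. The \emph{energy measure} of $u:\Omega\to\R$ is
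$$\G_u(A):=\sum_{x\in A\cap\Omega}\ \sum_{y\in\Omega}c(x,y)\,(u(x)-u(y))^2,\qquad A\subseteq X.$$
For a positive function $w$ on $X$, the network $wc$ is $(x,y)\mapsto w(x)c(x,y)$. Its energy measures are $w\G_u$. If $\psi:\R\to\R$ is $1$-Lipschitz, then $\G_{\psi\circ u}\le\G_u$.

\section{Admissible networks and proof of Theorem \ref{thm:main}}\label{sec:admissible}

The construction takes place under the following assumption. It is unchanged when the metric is multiplied by a constant.

\begin{assumption}\label{ass}
The continuum $X$ satisfies (G.1) and (G.2) with $Q<2$. Numbers $q$ and $\alpha$ are fixed, with $Q<q<2$ and $0<\alpha<2-Q$.
\end{assumption}

The definition below involves three constants $a$, $K$ and $\de$, which are chosen in Theorem \ref{thm:scale}.

\begin{definition}[Admissible networks]\label{def:admissible}
Let $V\subseteq\Omega$ be an $s$-net of $X$. A network on $\Omega$ is \emph{admissible at scale $s$} with respect to $V$ if every neighbor of a point is within distance $3s$ of it, and the following conditions hold.
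\begin{itemize}
\item[(A.1)] $|u(x)-u(y)|^2\le a\,\G_u(B(x,11s))$ for all $u$ and all $x,y\in V$ with $d(x,y)\le3s$.
\item[(A.2)] $|u(x)-u(v)|^2\le\de^{-q}\,\G_u(B(v,11s))$ for all $u$, all $v\in V$ and all $x\in\Omega\cap B(v,s)$.
\item[(A.3)] For each $v\in V$ there is $h_v:\Omega\to[0,1]$ with $h_v=1$ on $B(v,s)$, $h_v=0$ off $B(v,11s)$, and $\G_{h_v}(X)\le K$.
\end{itemize}
\end{definition}

\begin{theorem}[Change of scale]\label{thm:scale}
Under Assumption \ref{ass} there are constants $a\ge1$, $K\ge 2C_04^Q$ and $\de\in(0,1/20)$, depending only on $C_0,Q,q,\alpha$, with the following property. Let $V\subseteq V'\subseteq\Omega$, where $V$ is an $s$-net and $V'$ is a $\de s$-net. Let $c$ be a network on $\Omega$, admissible at scale $\de s$ with respect to $V'$. Then there is $w:X\to[\de^{-\alpha},\de^{-2}]$ such that $\log w$ is $(\de s)^{-1}$-Lipschitz and $wc$ is admissible at scale $s$ with respect to $V$.
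\end{theorem}

The constants are the same before and after the change of scale. So the theorem can be iterated, and this leads to the next result.

\begin{theorem}[Existence of forms]\label{thm:limit}
Suppose that Assumption \ref{ass} holds and $\diam X=1/2$. There are a local resistance form on $X$, a constant $C$, and positive functions $r_0=1,r_1,r_2,\dots$ on $X$ such that
\begin{equation}\label{eq:r}
\de^2\le\frac{r_{k+1}(x)}{r_k(x)}\le\de^\alpha,\qquad |\log r_k(x)-\log r_k(y)|\le2\de^{-k}d(x,y),
\end{equation}
and
\begin{equation}\label{eq:R}
C^{-1}r_k(x)\le R(x,y)\le C\,r_k(x)\qquad\text{whenever }\de^{k+1}\le d(x,y)<\de^k.
\end{equation}
\end{theorem}

The dimension bound in the last statement is essentially that of \cite{Ki3,Sas}. We include a proof in the form that we need.

\begin{theorem}[Necessary conditions]\label{thm:necessary}
Let $(\E,\F)$ be a local resistance form on a continuum $X$, and let $\dim_A(X,R)<s<\infty$. Then $(X,R)$ is of bounded turning and $\Cdim(X,R)\le 2s/(s+1)$.
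\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If a form exists, then $(X,R)$ is doubling. Theorem \ref{thm:necessary} shows that $X$ is of bounded turning and $\Cdim X<2$. It also gives the inequality ``$\ge$'' in \eqref{eq:formula}.

Conversely, let $X$ be of bounded turning and $\Cdim X<Q<2$. Change the metric as in Lemma \ref{lem:normal}, and take the form of Theorem \ref{thm:limit}. Let $x,y,z$ be points with $y,z\ne x$, and put $t=d(x,y)/d(x,z)$. If $k$ and $l$ are the indices in \eqref{eq:R} for $(x,y)$ and $(x,z)$, then $\de^{k-l}<t/\de$. By \eqref{eq:r},
$$\frac{R(x,y)}{R(x,z)}\le C^2\max\{\de^{\alpha(k-l)},\de^{2(k-l)}\}\le C^2\max\{(t/\de)^\alpha,(t/\de)^2\}.$$
Hence $R$ is quasisymmetric to $d$.

Consider an $R$-ball with center $x$ and radius $s$. Let $k$ be the least integer with $r_k(x)\le Cs$. By \eqref{eq:R} the ball lies in the $d$-ball $B(x,\de^k)$. If $y,y'\in B(x,\de^k)$ and $d(y,y')<\de^{k+i}$, then \eqref{eq:r} and \eqref{eq:R} give $R(y,y')\le C'\de^{\alpha i}s$. Given $r\le s$, let $i\ge0$ be least with $C'\de^{\alpha i}s<r$. A subset of the ball that is $r$-separated for $R$ is then $\de^{k+i}$-separated for $d$. So it has at most $C_0\de^{-iQ}\le C''(s/r)^{Q/\alpha}$ points. Thus $\dim_A(X,R)\le Q/\alpha$. Letting $\alpha\to2-Q$ and $Q\to\Cdim X$ proves \eqref{eq:formula}.
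\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
(1) If $m<\ell^2$ squares are kept, the Assouad dimension is $\log m/\log\ell<2$. Two level-$k$ copies of the set in touching squares have only finitely many relative positions. So there is $b>0$ such that any two level-$k$ copies either meet or are at distance at least $b\ell^{-k}$. The copies are connected, and bounded turning follows.

(2) The Julia set $J$ of such a map $f$ is connected and locally connected \cite[Lemma 2.1]{CGZ}. It is porous \cite{PU}, and porous planar sets have Assouad dimension less than two \cite{Lu}. We recall why it is of bounded turning.

For $z\in J$ take a small round disk $D$ centered at $z$, containing no postcritical point except possibly $z$. Take a path-connected relatively open set $O\subset J$ with $z\in O\Subset D$, and a concentric disk $D'\Subset D$ with $J\cap D'\subset O$. Finitely many of the disks $\frac12D'$ cover $J$. Given $x\in J$ and $n\ge0$, choose one that contains $f^n(x)$. Let $D_n$ and $D_n'$ be the components of $f^{-n}(D)$ and $f^{-n}(D')$ containing $x$, and put $\rho_n=\dist(x,\partial D_n')$.

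The map $f^n:D_n\to D$ is conformally a power map of uniformly bounded degree. Hence $O_n:=D_n\cap f^{-n}(O)$ is connected and contains $J\cap D_n'$. The Koebe theorem gives $\diam O_n\le C\rho_n$. The Schwarz lemma and the Lipschitz continuity of $f$ give $\rho_{n+1}\ge\rho_n/C$. Also $\rho_n\to0$, since $x\in J$. So for $y\in J$ close to $x$ there is $n$ with $\rho_{n+1}\le\dist(x,y)<\rho_n$. Then $\ol{O_n}$ contains $x$ and $y$ and has diameter at most $C^2\dist(x,y)$.

(3) Such a boundary is doubling and of bounded turning \cite{BK}.
\end{proof}

\begin{remark}\label{rmk:spectral}
For $s>\dim_A(X,R)$ there is a doubling measure that gives mass at least a constant times $r^s$ to every $R$-ball of radius $r\le1$ \cite{VK}. The heat kernel for this measure satisfies $p_t(x,x)\le Ct^{-s/(s+1)}$ for $t\le1$ \cite[Chapter 10]{Ki2}. So its spectral dimension is at most $2s/(s+1)$. By \eqref{eq:formula}, this number can be made arbitrarily close to $\Cdim X$.
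\end{remark}

\section{Existence of wirings}\label{sec:wiring}

Throughout this section $X$ satisfies (G.1) and (G.2). A number is called \emph{uniform} if it depends only on $C_0$ and $Q$.

\begin{proposition}[Existence of wirings]\label{prop:wiring}
There is a uniform $\ep\in(0,1)$ with the following property. For every $1$-net $V$ there are two finite families of subcontinua of diameter at most $1$, called \emph{clusters} and \emph{bridges}, such that
\begin{itemize}
\item[(W.1)] the clusters cover $V$, distinct clusters are at distance at least $\ep$, and so are distinct bridges;
\item[(W.2)] each bridge meets exactly two clusters, and is at distance at least $\ep$ from all the other clusters;
\item[(W.3)] for $x,y\in V$ with $d(x,y)\le3$ there is a chain $S_0,T_1,S_1,\dots,T_l,S_l$ in $B(x,10)$, where the $S_i$ are distinct clusters, $x\in S_0$, $y\in S_l$, and $T_i$ is a bridge meeting $S_{i-1}$ and $S_i$.
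\end{itemize}
\end{proposition}

The first lemma reduces the construction to graph theory; compare \cite{Ma}. Put $m:=\lceil C_05^Q\rceil$.

\begin{lemma}\label{lem:cover}
Let $Z$ be an $\eta$-net. There are subcontinua $L_z$, $z\in Z$, with $\ol B(z,\eta)\subseteq L_z\subseteq\ol B(z,2\eta)$, such that any two of them either meet or are at distance at least $\eta/m$.
\end{lemma}

\begin{proof}
Closed balls are connected by (G.2). Treat the points of $Z$ one at a time, and start with $L_z=\ol B(z,\eta)$. If an earlier $L_y$ is at a positive distance less than $\eta/m$ from $L_z$, add to $L_z$ a subcontinuum of diameter less than $\eta/m$ joining them. Repeat as long as possible.

After $i\le m$ additions we have $L_z\subseteq\ol B(z,\eta+i\eta/m)$. A further addition makes $L_z$ meet a new set $L_y$ with $y\in B(z,5\eta)$. There are at most $m$ such $y$. So the process stops after at most $m$ additions.
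\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:wiring}]
Let $\eta\le1/10$, to be fixed in Step 3. Extend $V$ to an $\eta$-net $Z$. Let $H$ be the graph on $Z$ in which distinct $y,z$ are adjacent when $L_y\cap L_z\ne\emptyset$. Adjacent vertices are at distance at most $4\eta$, and all degrees are at most $m$. Subsets of $Z$ are regarded as induced subgraphs of $H$.

Put $L_A:=\bigcup_{z\in A}L_z$. If $A$ is connected, then $L_A$ is a subcontinuum. If $A$ and $A'$ are disjoint and not adjacent, then $\dist(L_A,L_{A'})\ge\ep:=\eta/m$.

By a \emph{pair} we mean a set $e=\{x,y\}\subseteq V$ with $0<d(x,y)\le3$. Choose a subcontinuum of diameter at most $3$ containing $e$, and let $\Pi_e$ be the set of $z$ for which $L_z$ meets it. Then $\Pi_e$ is connected, contains $e$, and has diameter less than $4$. Color the pairs with a uniform number of colors, so that distinct pairs within distance $10$ of each other have different colors.

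\smallskip\noindent\textbf{Step 1.} Draw the strands.

We construct disjoint paths in $H$, called \emph{strands}. At the start the strands are the single points of $V$. The pairs are treated one at a time, in the order of their colors.

When the turn of $e$ comes, let $Y_e$ be the union of the present strands that meet $\Pi_e$ or are adjacent to it. The set $Y_e\cup\Pi_e$ is connected. If $Y_e$ is not, take a shortest path in $Y_e\cup\Pi_e$ among those joining two different components of $Y_e$. Delete its two endpoints. What remains is a non-empty path in $\Pi_e\sm Y_e$. We declare it a new strand and add it to $Y_e$. This lowers the number of components of $Y_e$, and we repeat until $Y_e$ is connected.

By minimality, the new strand is an induced path, and only its first and last vertices can be adjacent to the previous $Y_e$. It lies in $\Pi_e$, so it neither meets nor is adjacent to any strand outside $Y_e$. At the end of the turn, $Y_e$ is a connected set containing $e=\{x,y\}$, and $Y_e\subset B(x,9)$.

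\smallskip\noindent\textbf{Step 2.} Count the branching.

The number of strands created for $e$ is less than the number of strands in $Y_e$ at the beginning of its turn. Each of those is a point of $V$ within distance $5$ of $e$, or was created for a pair of an earlier color within distance $10$ of $e$. By induction on the color, the number of strands created for each pair has a uniform bound. This bound does not depend on $\eta$.

Let $Y$ be the union of all strands. The first and last vertices of a strand are its \emph{ends}. Call a vertex of $Y$ \emph{special} if it is an end or is adjacent to an end. Then every ball of radius $1$ contains at most $n_0$ special vertices, where $n_0$ is uniform and independent of $\eta$.

By Step 1, if two different strands contain adjacent vertices, then the vertex on the later strand is an end. Hence a non-special vertex has exactly two neighbors in $Y$, namely those on its own strand.

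\smallskip\noindent\textbf{Step 3.} Cut the strands.

Fix $\eta:=1/(10(n_0+2))$. Let $\Xi$ be a maximal set of pairwise non-adjacent non-special vertices of $Y$. The \emph{clusters} are the sets $L_A$, where $A$ is a component of $Y\sm\Xi$. The \emph{bridges} are the sets $L_z$, where $z\in\Xi$ and the two neighbors of $z$ in $Y$ lie in different components of $Y\sm\Xi$.

By maximality, a non-special vertex of $Y\sm\Xi$ is adjacent to $\Xi$, so it has at most one neighbor in $Y\sm\Xi$. Hence all interior vertices of a simple path in $Y\sm\Xi$ are special. A simple path with $n_0+3$ vertices would put $n_0+1$ special vertices in a ball of radius $1$. So simple paths in $Y\sm\Xi$ have at most $n_0+2$ vertices, and each cluster has diameter at most $4\eta(n_0+2)<1$. Bridges have diameter at most $4\eta$.

The points of $V$ are special, so they lie in clusters. Properties (W.1) and (W.2) now follow from the separation of non-adjacent sets. For (W.3), follow a simple path from $x$ to $y$ in $Y_e$. Each time it passes through $\Xi$, it either returns to the same cluster or crosses a bridge. Removing loops gives the chain.
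\end{proof}

By (W.1) and (G.1), there is a uniform integer $N$ that bounds the number of clusters and bridges meeting any ball of radius $11$.

\section{Proof of Theorem \ref{thm:scale}}\label{sec:scale}

We rescale the metric so that $s=1$, and fix a wiring for $V$. Set
$$a:=4N^2,\qquad K:=\max\{4N,\ 2C_04^Q\}.$$
In this section $C$ denotes constants that depend only on $C_0,Q,q,\alpha$. They may involve $a$, $K$ and $\ep$, but not $\de$. The symbol $o(1)$ denotes a quantity that tends to zero with $\de$, at a rate depending only on the same data. We put
$$\sigma:=2\de\log(1/\de),$$
and take $\de$ so small that $14\de\le\sigma\le\ep/100$. It will be decreased finitely many times. The measures $\G_u$ are those of the given network $c$, and $h_z$, $z\in V'$, are its functions from (A.3).

\subsection{Two estimates for the fine network}

\begin{lemma}\label{lem:osc}
Let $L$ be a subcontinuum with $\diam L\le1$. For all $u$ and all $x,y\in\Omega\cap\N(L,\de)$,
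$$|u(x)-u(y)|^2\le9\de^{-q}\,\G_u(\N(L,13\de)).$$
\end{lemma}

\begin{proof}
Choose $z,z'\in V'$ with $x\in B(z,\de)$ and $y\in B(z',\de)$. The $\de$-balls around $V'$ cover the connected set $L$. So there is a sequence of distinct points of $V'\cap\N(L,2\de)$ from $z$ to $z'$, with steps of length less than $3\de$. It has at most $C\de^{-Q}$ terms, and the $11\de$-balls around them have overlap at most $C$. By (A.1) and the Cauchy--Schwarz inequality,
$$|u(z)-u(z')|^2\le C\de^{-Q}\,\G_u(\N(L,13\de))\le\de^{-q}\,\G_u(\N(L,13\de))$$
for small $\de$, because $q>Q$. By (A.2), the last expression also bounds $|u(x)-u(z)|^2$ and $|u(y)-u(z')|^2$.
\end{proof}

Let $A$ be a compact set contained in a ball of radius $5$, and let $\rho\in\{\ep/8,\ep/4\}$. Define
$$\phi:=\min\big\{1,\max\{0,\,2-\dist(\cdot,A)/\rho\}\big\},\qquad \chi_{A,\rho}:=\frac{\sum_{z\in V'}\phi(z)h_z}{\sum_{z\in V'}h_z}.$$
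The denominator is at least $1$ on $\Omega$, and $0\le\chi_{A,\rho}\le1$.

\begin{lemma}\label{lem:cutoff}
The function $\chi=\chi_{A,\rho}$ has the following properties.
\begin{itemize}
\item[(1)] If $\dist(x,A)\le\rho-14\de$, then $\chi=1$ at $x$ and at its neighbors. If $\dist(x,A)\ge2\rho+14\de$, then $\chi=0$ at $x$ and at its neighbors.
\item[(2)] $\G_\chi(B(z,\de))\le C\de^2$ for each $z\in V'$, and $\G_\chi(X)\le C\de^{2-Q}$.
\end{itemize}
\end{lemma}

\begin{proof}
The values of $\chi$ at $x$ and at its neighbors are averages of values of $\phi$ on $B(x,14\de)$. This gives (1).

Let $z_0\in V'$, let $x\in\Omega\cap B(z_0,\de)$, and let $y$ be a neighbor of $x$. Write $\Delta f:=f(x)-f(y)$. Only the points of $J:=V'\cap B(z_0,15\de)$ contribute to $\chi(x)$ and $\chi(y)$, and $\#J\le C$. With $h:=\sum_{z\in J}h_z$ we have $|\Delta(h_z/h)|\le|\Delta h_z|+|\Delta h|$. Therefore
$$|\Delta\chi|=\Big|\sum_{z\in J}(\phi(z)-\phi(z_0))\,\Delta(h_z/h)\Big|\le C\de\sum_{z\in J}|\Delta h_z|.$$
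Squaring, summing and using (A.3) gives the first bound in (2). The second follows, since $\G_\chi$ is carried by at most $C\de^{-Q}$ of the balls $B(z,\de)$.
\end{proof}

\subsection{Pipes and the adjustment of bridges}
For a compact set $A$ put $e_A:=\exp(-\dist(\cdot,A)/\de)$. Given a number $t_T\in[0,\de^{-2}]$ for each bridge $T$, define
\begin{equation}\label{eq:w}
w:=\max\Big\{\de^{-\alpha},\ \max_S\de^{-2}e_S,\ \max_Tt_Te_T\Big\},
\end{equation}
where $S$ runs over the clusters and $T$ over the bridges. Then $\de^{-\alpha}\le w\le\de^{-2}$, and $\log w$ is $\de^{-1}$-Lipschitz. We call $\N(A,\sigma)$ the \emph{pipe} of a cluster or bridge $A$. Outside this pipe the term of $A$ in \eqref{eq:w} is at most $1$. So $w=\de^{-\alpha}$ outside the union of the pipes.

Let $T$ be a bridge meeting the clusters $S$ and $S'$, and put $U_T:=\N(T,\ep/2)$. By (W.1) and (W.2), the only pipes meeting $U_T$ are those of $T$, $S$ and $S'$. So the restriction of $w$ to $U_T$ depends on $t_T$ and on no other parameter. Define
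$$\capa_T(t_T):=\min\ (w\G_u)(U_T),$$
where the minimum is over all $u:\Omega\to[0,1]$ with $u=1$ on $\N(S,\de)$ and $u=0$ on $\N(S',\de)$. It does not change when $S$ and $S'$ are exchanged. It is continuous in $t_T$, since the competitors form a compact set.

\begin{lemma}\label{lem:tune}
If $\de$ is small, each $t_T$ can be chosen so that $\capa_T(t_T)=1$.
\end{lemma}

\begin{proof}
Let $t_T=0$. The function $\chi_{S,\ep/4}$ is a competitor, and its energy measure vanishes on the pipes of $S$ and $S'$. On the rest of $U_T$ we have $w=\de^{-\alpha}$. So $\capa_T(0)\le C\de^{2-Q-\alpha}<1$.

Let $t_T=\de^{-2}$. Then $w\ge e^{-13}\de^{-2}$ on $\N(T,13\de)$. Since $T$ meets both clusters, every competitor takes the values $0$ and $1$ on $\Omega\cap\N(T,\de)$. Lemma \ref{lem:osc} gives $\capa_T(\de^{-2})\ge\de^{q-2}/(9e^{13})>1$. The intermediate value theorem finishes the proof.
\end{proof}

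We fix these values of $t_T$, and hence the weight $w$.

\subsection{Admissibility of the weighted network}

\begin{proof}[Proof of Theorem \ref{thm:scale}]
The networks $wc$ and $c$ have the same neighbors. We check the three conditions at scale $1$.

\smallskip\noindent\textbf{Step 1.} Condition (A.2).

Let $v\in V$ and $x\in\Omega\cap B(v,1)$. Apply Lemma \ref{lem:osc} to a subcontinuum of diameter less than $1$ containing $x$ and $v$. Since $w\ge\de^{-\alpha}\ge9$, we obtain $|u(x)-u(v)|^2\le\de^{-q}(w\G_u)(B(v,11))$.

\smallskip\noindent\textbf{Step 2.} Condition (A.1).

Let $x,y\in V$ with $d(x,y)\le3$, and take the chain of (W.3). Put $M:=(w\G_u)(B(x,11))^{1/2}$. Let $I_i$ be the smallest interval containing the values of $u$ on the non-empty set $\Omega\cap\N(S_i,\de)$. We have $w\ge e^{-13}\de^{-2}$ on $\N(S_i,13\de)$. So Lemma \ref{lem:osc} bounds the length of $I_i$ by $(9e^{13}\de^{2-q})^{1/2}M\le M$.

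Suppose that $I_{i-1}$ and $I_i$ are at distance $\gamma>0$. An affine function of $u$ with slope $\pm1/\gamma$, truncated to $[0,1]$, is then a competitor for $\capa_{T_i}$. Hence $1\le M^2/\gamma^2$, that is, $\gamma\le M$. Adding the lengths and the gaps gives $|u(x)-u(y)|\le2NM$. This is (A.1).

\smallskip\noindent\textbf{Step 3.} The test function for (A.3).

Fix $v\in V$. Call a cluster \emph{inner} if it meets $B(v,3)$, and \emph{outer} otherwise. Call a bridge \emph{inner} or \emph{outer} if both of its clusters are so, and \emph{mixed} otherwise. There are at most $N$ mixed bridges. They lie in $B(v,5)\sm B(v,2)$.

Let $A\subset B(v,5)$ be the union of $\ol B(v,1)$ with all inner clusters and inner bridges. The outer clusters and outer bridges are at distance at least $\ep$ from $A$. Put $g:=\chi_{A,\ep/4}$. By Lemma \ref{lem:cutoff}\,(1), $g=1$ at the points of the inner pipes and at their neighbors. Likewise $g=0$ at the points of the outer pipes and at their neighbors. In particular $\G_g$ vanishes on all these pipes.

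For a mixed bridge $T$, let $u_T$ be a minimizer for $\capa_T$ that equals $1$ near its inner cluster and $0$ near its outer cluster. Put $\zeta_T:=\chi_{T,\ep/8}$ and $O_T:=\N(T,\ep/3)$. The sets $O_T$ are disjoint. The function $\zeta_T$ equals $1$ at the points of the pipe of $T$ and at their neighbors. It vanishes at the points outside $O_T$ and at their neighbors. Define
$$h:=g+\sum_{T\text{ mixed}}\zeta_T\,(u_T-g).$$
Then $0\le h\le1$, $h=1$ on $B(v,1)$, and $h=0$ off $B(v,11)$.

\smallskip\noindent\textbf{Step 4.} The energy of $h$.

Outside the sets $O_T$ we have $\G_h=\G_g$, and $w=\de^{-\alpha}$ wherever $\G_g$ is non-zero. So this region contributes at most $C\de^{2-Q-\alpha}=o(1)$ to $(w\G_h)(X)$.

Fix a mixed bridge $T$ and write $\zeta=\zeta_T$. For $x\in\Omega\cap O_T$ and a neighbor $y$ of $x$, with $\Delta f=f(x)-f(y)$, we have
$$\Delta h=\zeta(x)\,\Delta u_T+(1-\zeta(x))\,\Delta g+(u_T(y)-g(y))\,\Delta\zeta.$$
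Let $E_1,E_2,E_3$ be the sums, over all such $(x,y)$, of $w(x)c(x,y)$ times the squares of the three terms. Then $(w\G_h)(O_T)\le3(E_1+E_2+E_3)$.

We have $E_1\le(w\G_{u_T})(U_T)=1$. The second term vanishes when $x$ lies in any pipe, so $E_2\le\de^{-\alpha}\G_g(X)=o(1)$. In $E_3$, the points $x$ in the pipe of $T$ contribute nothing. The points with $w(x)=\de^{-\alpha}$ contribute at most $\de^{-\alpha}\G_\zeta(X)=o(1)$.

Each remaining point $x$ lies in the pipe of one of the two clusters of $T$, say $S$, and satisfies $w(x)=\de^{-2}e_S(x)$. For a neighbor $y$ of $x$, the number $g(y)$ equals the constant value of $u_T$ on $\N(S,\de)$. By (G.2), join $x$ to a nearest point of $S$ by a subcontinuum of diameter $\dist(x,S)$, and join $x$ to $y$ by one of diameter at most $3\de$. Let $L$ be their union. Every point of $\N(L,13\de)$ is within $\dist(x,S)+16\de$ of $S$. Hence
$$w\ge e^{-16}w(x)\ \text{ on }\N(L,13\de),\qquad\text{and}\qquad\N(L,13\de)\subseteq B(x,2\sigma).$$
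The set $\Omega\cap\N(L,\de)$ contains $y$ and a point of $\N(S,\de)$. So Lemma \ref{lem:osc} gives
$$w(x)\,(u_T(y)-g(y))^2\le C\de^{-q}\,(w\G_{u_T})(B(x,2\sigma)).$$

Group these points $x$ according to a point $z\in V'$ with $x\in B(z,\de)$. The balls $B(z,3\sigma)$ that occur lie in $U_T$, and their overlap is at most $C(\sigma/\de)^Q$. By Lemma \ref{lem:cutoff}\,(2), the remaining part of $E_3$ is at most
$$C\de^{-q}\sum_z\G_\zeta(B(z,\de))\,(w\G_{u_T})(B(z,3\sigma))\le C\de^{2-q}\,(\log(1/\de))^Q=o(1).$$
Altogether $(w\G_h)(X)\le3N+o(1)\le K$ for small $\de$. This proves (A.3).
\end{proof}

\section{Proof of Theorem \ref{thm:limit}}\label{sec:limit}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
The number $\de$ is now fixed, and constants may depend on it. Choose nested $\de^k$-nets $V_0\subseteq V_1\subseteq\cdots$. Their union $V_*$ is dense in $X$.

\smallskip\noindent\textbf{Step 1.} Construct the finite networks.

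Fix $n$. On $\Omega=V_n$ define $c_n^n(x,y)=1$ if $0<d(x,y)\le3\de^n$, and $c^n_n(x,y)=0$ otherwise. This network is admissible at scale $\de^n$. Indeed, (A.1) and (A.2) are immediate, and in (A.3) we take the indicator function of $v$.

For $k=n-1,\dots,0$, Theorem \ref{thm:scale} gives a weight $w_k^n$ such that $c_k^n:=w_k^nc_{k+1}^n$ is admissible at scale $\de^k$ with respect to $V_k$. Put $r_k^n:=(w_0^n\cdots w_{k-1}^n)^{-1}$, so that $c_0^n=c_k^n/r_k^n$. These functions satisfy \eqref{eq:r}, because $\log w_j^n$ is $\de^{-j-1}$-Lipschitz. In particular $r_k^n\le\de^{\alpha k}$, and $r_k^n$ varies by a bounded factor on each ball of radius $20\de^k$.

Let $E^n(u)$ be the total energy of $u$ in the network $c_0^n$. Conditions (A.1) and (A.2) for $c_k^n$ give
\begin{equation}\label{eq:upper}
|u(x)-u(y)|^2\le C\,r_k^n(x)\,E^n(u)\qquad(x,y\in V_n,\ d(x,y)<\de^k,\ k\le n).
\end{equation}
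Let $h^n_{k,v}$, $v\in V_k$, be the functions in (A.3) for $c_k^n$. Their energy measures are carried by $B(v,14\de^k)$, so
\begin{equation}\label{eq:tent}
E^n(h^n_{k,v})\le C/r_k^n(v).
\end{equation}

\smallskip\noindent\textbf{Step 2.} Pass to the limit.

For $m<n$ and $u:V_m\to\R$ put
$$E_m^n(u):=\min\{E^n(f):f|_{V_m}=u\}.$$
This is a quadratic form, and it does not increase when $u$ is composed with a $1$-Lipschitz function. For fixed $m$ these forms are bounded in $n$. To see this, take $f=\sum_{v\in V_m}u(v)h^n_{m+1,v}$ and use \eqref{eq:tent}.

Pass to a subsequence of $n$ along which $E_m^n\to E_m$ for every $m$, $r_k^n\to r_k$ uniformly for every $k$, and every $h^n_{k,v}$ converges pointwise on $V_*$. The functions $r_k$ satisfy \eqref{eq:r}. For $u\in C(X)$ the numbers $E_m(u|_{V_m})$ increase with $m$. Define
$$\E(u):=\lim_{m\to\infty}E_m(u|_{V_m}),\qquad\F:=\{u\in C(X):\E(u)<\infty\}.$$
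Then $\E$ is a quadratic form on $\F$, it vanishes on constants, and it is lower semicontinuous under pointwise convergence. It does not increase under composition with $1$-Lipschitz functions, which gives (R.3).

From \eqref{eq:upper} and the density of $V_*$ we obtain
\begin{equation}\label{eq:upperlimit}
|u(x)-u(y)|^2\le C\,r_k(x)\,\E(u)\qquad(u\in\F,\ d(x,y)<\de^k).
\end{equation}
This is the upper bound in \eqref{eq:R}. Taking $k=0$ shows that $\E$ vanishes only on constants. It also shows that an $\E$-Cauchy sequence, normalized at one point, converges uniformly. Lower semicontinuity then gives (R.1).

By \eqref{eq:upper} and \eqref{eq:tent}, the limit of $h^n_{k,v}$ is uniformly continuous on $V_*$. It extends to a function $h_{k,v}\in C(X)$ that equals $1$ on $B(v,\de^k)$ and vanishes off $\ol B(v,11\de^k)$. For every $m$ we have $E_m(h_{k,v}|_{V_m})\le\liminf_nE^n(h^n_{k,v})$. Hence $\E(h_{k,v})\le C/r_k(v)$.

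Let $\de^{k+1}\le d(x,y)<\de^k$, and choose $v\in V_{k+2}$ with $x\in B(v,\de^{k+2})$. Since $\de<1/20$, the function $h_{k+2,v}$ equals $1$ at $x$ and $0$ at $y$. So $R(x,y)\ge r_{k+2}(v)/C\ge r_k(x)/C'$. This proves \eqref{eq:R}, and (R.2) follows from it. The space $\F$ is a vector lattice that contains the constants and separates points. By the Stone--Weierstrass theorem it is dense in $C(X)$.

\smallskip\noindent\textbf{Step 3.} Locality.

Let $u,v\in\F$ be non-zero, with supports at distance $4\theta>0$. For $\tau>0$ put $\psi(t):=t-\max\{-\tau,\min\{t,\tau\}\}$. Let $m$ be so large that
$$\de^m<\theta\qquad\text{and}\qquad C\de^{\alpha m}(\E(u)+\E(v)+1)<\tau^2,$$
with $C$ as in \eqref{eq:upper}. Let $u^n$ and $v^n$ be extensions of $u|_{V_m}$ and $v|_{V_m}$ to $V_n$ with least energy. For large $n$ in our subsequence, $E^n(u^n)\le\E(u)+1$.

A point of $V_n$ outside $\N(\supp u,\theta)$ is within distance less than $\de^m$ of a point of $V_m$ at which $u$ vanishes. So $|u^n|<\tau$ there, by \eqref{eq:upper}. Thus $\psi\circ u^n$ vanishes outside $\N(\supp u,\theta)$, and the same holds for $v$. For large $n$ no point of one of these two neighborhoods has a neighbor in the other. Therefore
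$$E^n(\psi\circ u^n\pm\psi\circ v^n)=E^n(\psi\circ u^n)+E^n(\psi\circ v^n)\le E^n(u^n)+E^n(v^n).$$
Letting $n\to\infty$ and then $m\to\infty$ gives $\E(\psi\circ u\pm\psi\circ v)\le\E(u)+\E(v)$. Letting $\tau\to0$ gives $\E(u\pm v)\le\E(u)+\E(v)$ for both signs. Hence $\E(u,v)=0$, which is (R.4).
\end{proof}

\section{Proof of Theorem \ref{thm:necessary}}\label{sec:necessary}

In this section all balls are taken in the metric $R$. We use standard facts about strongly local regular Dirichlet forms \cite{FOT,St}. Each $u\in\F$ has an energy measure $\G_u$ of total mass $\E(u)$. Truncating $u$ does not increase $\G_u$. The space $\F$ is a lattice, and
$$\G_{\min\{u,v\}}=\mathbf 1_{\{u<v\}}\G_u+\mathbf 1_{\{u\ge v\}}\G_v.$$

\begin{lemma}\label{lem:point}
Suppose that $(X,R)$ is doubling. There is $C_1\ge1$ with the following property. Let $A$ be a relatively open and closed subset of $\ol B(y,r)$ containing $y$. Then there is $\zeta\in\F$ with $0\le\zeta\le1$, $\zeta(y)=1$, $\zeta=0$ off $A\cap B(y,r)$, and $\E(\zeta)\le C_1/r$.
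\end{lemma}

\begin{proof}
Let $\Sigma:=\{z:R(y,z)=r\}$. If $\Sigma$ is empty, then $A=B(y,r)=X$ by connectedness, and we take $\zeta=1$.

Otherwise cover $\Sigma$ by boundedly many balls $B(z_i,r/16)$ with $z_i\in\Sigma$. Choose $u_i\in\F$ with $u_i(y)=1$, $u_i(z_i)=0$ and $\E(u_i)\le2/r$. Then $u_i<1/2$ on $B(z_i,r/16)$. Let $u$ be the truncation of $2\min_iu_i-1$ to $[0,1]$. It equals $1$ at $y$, vanishes near $\Sigma$, and has energy at most $C_1/r$.

The sets $\supp u\cap A$ and $\supp u\sm A$ are compact and disjoint. By density and (R.3), some $\chi\in\F$ with values in $[0,1]$ equals $1$ on the first and $0$ on the second. Put $\zeta:=\min\{u,\chi\}$. By (R.4), $\E(u)=\E(\zeta)+\E(u-\zeta)\ge\E(\zeta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:necessary}]
Let $x\ne y$ and $r:=2C_1R(x,y)$. Suppose that $x$ and $y$ lie in different components of $\ol B(y,r)$. Then Lemma \ref{lem:point} applies with a set $A$ that omits $x$, and gives $1\le R(x,y)\E(\zeta)\le1/2$. This is absurd. So $X$ is of bounded turning.

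Next we show that, with the same $r$,
\begin{equation}\label{eq:local}
|u(x)-u(y)|^2\le2R(x,y)\,\G_u(B(y,r))\qquad(u\in\F).
\end{equation}
We may assume $u(x)=0$, $u(y)=1$ and $0\le u\le1$. Take $\zeta$ from Lemma \ref{lem:point} with $A=\ol B(y,r)$. Then
$$\frac1{R(x,y)}\le\E(\min\{u,\zeta\})\le\G_u(B(y,r))+\frac1{2R(x,y)},$$
and \eqref{eq:local} follows.

Finally we verify the hypothesis of Lemma \ref{lem:modulus} for $2s/(s+1)<p<2$. Let $x,r,\lambda,\theta,Z$ be as in that lemma, with $\lambda\theta<1$. For $y\in B(x,4r)$, the function $\zeta$ of Lemma \ref{lem:point} for $A=\ol B(y,r)$ is at least $1/2$ on $B(y,r/(4C_1))$. Add boundedly many of these functions, double the sum, and truncate. This gives $u\in\F$ with $u=1$ on $B(x,4r)$, $u=0$ off $B(x,5r)$, and $\E(u)\le C/r$. Put
$$\rho(z):=\sup\{|u(z)-u(z')|:R(z,z')\le\lambda\theta r\},\qquad z\in Z.$$
Its sum along every sequence in Lemma \ref{lem:modulus} is at least $1$.

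The remaining constants may depend on $\lambda$. By \eqref{eq:local} and bounded overlap, $\sum_Z\rho^2\le C\theta r\,\E(u)\le C\theta$. Moreover $\rho$ vanishes outside $B(x,6r)$, and this ball contains at most $C\theta^{-s}$ points of $Z$. By H\"older's inequality,
$$\sum_Z\rho^p\le C\,\theta^{\,p/2-s(1-p/2)}.$$
The exponent is positive, so $\Cdim(X,R)\le p$. Letting $p$ decrease to $2s/(s+1)$ proves the theorem.
\end{proof}

\end{document}
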